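\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sa}{\mathsf{a}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-integrability at every energy]{On the Non-Integrability of the Restricted Three-Body Problem at Every Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every mass ratio and every energy, the circular restricted three-body problem has no non-constant real-analytic first integral on the unbounded component of the energy hypersurface. Above the second critical value, this component is the whole hypersurface. The result holds in the plane and in space, and the integral need only be defined at the real points of a single level. The method also applies to three arbitrary positive masses, on each individual level of negative energy and nonzero angular momentum. The main step is a rigidity theorem at parabolic infinity, which shows that an analytic integral cannot depend on the asymptotic phase of an escaping orbit.
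\end{abstract}

\maketitle

\centerline{\small\textbf{Keywords:} Three-Body Problem $\cdot$ Non-Integrability $\cdot$ Parabolic Infinity $\cdot$ Scattering}
\smallskip
\centerline{\small\textbf{Mathematics Subject Classification:} 70F07 $\cdot$ 37J30 $\cdot$ 70H07 $\cdot$ 37J40}

\tableofcontents

\section{Introduction}

In the circular restricted three-body problem (CR3BP), a massless satellite is attracted by two primaries which revolve on circles. A central aim is to understand the flow on one prescribed energy hypersurface, with no small parameter available. Contact geometry has given results of this kind on the bounded components, starting with Albers, Frauenfelder, van Koert and Paternain \cite{AFvKP}; see also \cite{LS25,LS26}. For equal masses, Kim and Ruck \cite{KR} recently obtained the contact property and infinitely many periodic orbits between the first two critical values. They reach slightly higher energies by capping off the non-compact end. Integrable flows can also be of contact type and have infinitely many periodic orbits, so an older question remains: is there an exceptional mass ratio and energy at which the problem has an additional analytic integral?

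We answer this question for every hypersurface that reaches infinity. Let $0<\mu<1$ be the mass ratio. In rotating coordinates the Hamiltonian is
\[
H(Q,P)=\frac12|P|^2-(Q_1P_2-Q_2P_1)-\frac{1-\mu}{|Q+\mu e_1|}-\frac{\mu}{|Q-(1-\mu)e_1|},
\]
where $Q,P\in\R^2$ or $Q,P\in\R^3$, and $e_1$ is the first basis vector. Remove the equilibria, if any, from $H^{-1}(c)$, and let $\Sigma_c$ be the component on which $Q$ is unbounded. When $c$ exceeds the second critical value $H(L_2)$, there is no other component.

\begin{theorem}\label{thm:restricted}
Let $0<\mu<1$ and $c\in\R$. In both the planar and the spatial CR3BP, every real-analytic first integral $F\colon\Sigma_c\to\R$ is constant.
\end{theorem}

Poincar\'e \cite{Po} excluded integrals which are also analytic in $\mu$ near $\mu=0$. Algebraic integrals were excluded by Siegel \cite{Si}, and on each level of the planar problem by Sadetov \cite{Sa}. Yagasaki \cite{Ya} proved complex meromorphic non-integrability near the primaries for every $\mu$. These theorems do not apply to a function which is analytic only along one real level. For such functions, the results known to us come from horseshoes in the planar problem, see \cite{Mo}. Horseshoes have been found for small $\mu$ \cite{LlS,BM}, at particular parameters with computer assistance \cite{CGMSZ}, and for large Jacobi constants \cite{Xi,GMS}. The closest result is due to Guardia, Mart\'in and Seara \cite{GMS}, who treat every $\mu$ when the Jacobi constant is sufficiently large.

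\begin{remark}
The proof uses $F$ only on $\Sigma_c\cap\{|Q|>R_0\}$, where $R_0$ is arbitrarily large. It does not produce a horseshoe, and we make no claim about topological entropy. It also says nothing about the bounded components for $c\le H(L_2)$.
\end{remark}

The argument extends to three bodies of positive mass. Fix their center of mass at the origin. Let $\Sigma_{E,J}$ be the set of states with energy $E$ and angular momentum vector $J\ne0$, with the relative equilibria removed. This is a real-analytic manifold.

\begin{theorem}\label{thm:full}
Let $m_1,m_2,m_3>0$, $E<0$ and $J\neq0$. In both the planar and the spatial three-body problem, every real-analytic first integral $F\colon\Sigma_{E,J}\to\R$ is locally constant.
\end{theorem}

Again the level is prescribed, and $F$ need not extend to nearby levels. For algebraic and meromorphic integrals see \cite{Br,Ts}. Maciejewski, Przybylska and Combot \cite{MPC} proved that the planar $n$-body problem is not rationally integrable on any complex level with $(E,J)\ne(0,0)$. On real levels of the planar problem, symbolic dynamics has been constructed for small \cite{Moe} and for large \cite{GMPS} angular momentum.

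\begin{remark}
The hypothesis $E<0$ is necessary. For $E\geq0$, the Lagrange--Jacobi identity shows that the moment of inertia has a unique, nondegenerate minimum along each regularized solution. Its value is an analytic first integral. For $J=0$ in space, the plane of motion is an additional integral. We do not treat the planar problem with $J=0$.
\end{remark}

Both theorems rest on a local statement. Let $x$ be the inverse distance of the third body, $y$ its radial velocity, and $w\in\R^d$ the remaining slow variables. Near parabolic infinity $x=y=0$, one revolution of the binary defines a real-analytic map
\begin{equation}\label{eq:germ}
f(x,y,w)=(x,y,w)+x^2\,\Xi(x,y,w),\qquad \Xi(0,y,w)=(-a_1y,\,-a_2,\,*),
\end{equation}
where $a_1,a_2$ are positive analytic functions of $(y,w)$. The fixed points $(0,y,w)$ with $y>0$ are the limits of orbits which escape with positive speed.

\begin{theorem}\label{thm:local}
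Let $f$ be a germ at the origin of the form \eqref{eq:germ}. Let $F$ be real-analytic on the part $\{x>0\}$ of a neighborhood of the origin, with $F\circ f=F$. Then for every fixed point $p=(0,y,w)$ with $y>0$ sufficiently close to the origin, there is a continuous curve $W\colon[0,\infty)\to\{x>0\}$ such that
\[
W(t+1)=f(W(t)),\qquad \lim_{t\to\infty}W(t)=p,\qquad F\circ W\ \text{is constant}.
\]
\end{theorem}

No condition is imposed on $F$ as $x\to0$. For the proof, we regard the Fourier coefficients of $F\circ W$ as functions of the escape energy $h$. They are bounded and holomorphic in a sector of opening larger than $\pi$. For $h<0$ orbits come back after a time of order $|h|^{-3/2}$, and this strong twist forces the coefficients to be $O(e^{-\fc/h})$ as $h\to0^+$. The Phragm\'en--Lindel\"of principle then shows that they vanish.

By analytic continuation, $F$ is independent of the asymptotic phase at all escape speeds. This supplies the missing small parameter, because every level contains arbitrarily fast flybys. A first-order computation of their scattering shows that $F$ is constant.

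Several ingredients are borrowed. The compactification at infinity goes back to McGehee \cite{McG}, and the twist is the one behind the horseshoes in \cite{Mo}. We use Neishtadt's interpolation of maps by flows \cite{Ne} in the form given by Gelfreich and Vieiro \cite{GV}. Uniqueness in wide sectors is familiar from Borel summation; for Gevrey estimates at parabolic infinity see \cite{BFM}. In the full problem, a distant flyby exchanges exponentially little energy with the binary \cite{He}. We detect this exchange by complex continuation, as is done for separatrix splitting \cite{GMS}.

Throughout, $C$ and $\fc$ denote positive constants which may change from line to line.


\section{The three-body problem near infinity}

\subsection{Jacobi coordinates}

We treat all cases together and regard $\R^2$ as the horizontal plane in $\R^3$. For a vector $Q$ we write $Q_\pm=Q_1\pm iQ_2$. Normalize $m_1+m_2=1$ and put
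\[
\kappa_1=-m_2,\quad \kappa_2=m_1,\quad \nu_1=m_1m_2,\quad \nu_2=\frac{m_3}{1+m_3},\quad M_k=m_1\kappa_1^k+m_2\kappa_2^k .
\]
Note that $M_1=0$ and that $M_k>0$ for even $k$. Let $q$ be the vector from the first body to the second, and let $Q$ be the vector from their center of mass to the third. The equations of motion are
\begin{equation}\label{eq:motion}
\ddot Q=(1+m_3)\nabla_QU,\qquad \ddot q=-\frac{q}{|q|^3}+\frac{m_3}{\nu_1}\nabla_qU,\qquad U=\sum_{j=1}^2\frac{m_j}{|Q-\kappa_jq|}.
\end{equation}
With $G=Q\times\dot Q$ and $\Lambda=\nu_1q\times\dot q$, the conserved quantities are
\[
E=\nu_1\Big(\frac12|\dot q|^2-\frac1{|q|}\Big)+\frac{\nu_2}2|\dot Q|^2-m_3U,\qquad J=\Lambda+\nu_2G .
\]
We may assume that $J$ points vertically upward. For elliptic binaries of inclination less than $\pi/2$ we use Poincar\'e's analytic coordinates $(\be,s)$. Here $s\in S^1=\R/2\pi\mathbb Z$ is the mean longitude, and $\be\in\R^5$ (or $\R^3$ in the plane) describes the Kepler ellipse. The Kepler flow is $\dot\be=0$, $\dot s=\sa^{-3/2}$, where $\sa=\sa(\be)$ is the semi-major axis.

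The CR3BP in inertial coordinates is the case $m_2=\mu$, $m_3=0$, $q=(\cos s,\sin s,0)$ and $\dot s=1$. There is then no variable $\be$, and
\[
H=\tfrac12|\dot Q|^2-U-G_3 .
\]
Rotation by the angle $-s$ leads to the rotating coordinates. So a first integral on $\Sigma_c$ pulls back to a first integral in the variables $(Q,\dot Q,s)$, invariant under simultaneous rotation of all bodies. We denote it by $F$ as well.

\subsection{Asymptotic states}

Set $x=1/|Q|$, $\hat Q=xQ$ and $y=\hat Q\cdot\dot Q$. Since $M_1=0$, we have $U=x+O(x^3)$. Hence \eqref{eq:motion} becomes
\begin{gather*}
\dot x=-x^2y,\qquad \dot y=-(1+m_3)x^2+O(x^3),\qquad \dot{\hat Q}=x^2\,G\times\hat Q,\\
\dot G=O(x^3),\qquad\dot\be=O(x^3),\qquad \dot s=\sa^{-3/2}+O(x^3).
\end{gather*}
These equations and the conserved quantities extend analytically across $x=0$. There the conservation laws read
\begin{equation}\label{eq:laws}
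\frac{y^2}2-G_3=c,\qquad\text{respectively}\qquad \frac{\nu_2y^2}2-\frac{\nu_1}{2\sa}=E,\quad \Lambda+\nu_2G=J .
\end{equation}

An \emph{asymptotic state} is a tuple $(y,\hat Q,G,\be)$ with $G\perp\hat Q$ which satisfies \eqref{eq:laws}, and for which $\hat Q$ is not perpendicular to the plane of the binary. Let $\cZ$ be the set of these states. By varying $G$, varying $\sa$ and tilting the binary, we see that the equations \eqref{eq:laws} have independent differentials even when $y$ is held fixed. Thus $\cZ$ is a manifold with local coordinates of the form $(y,w)$, and $(x,y,w,s)$ are coordinates on the level near $x=0$. With $s$ as time, the flow is
\begin{equation}\label{eq:slow}
\frac{d}{ds}(x,y,w)=x^2\big(-\sa^{3/2}y+O(x),\ -(1+m_3)\sa^{3/2}+O(x),\ O(1)\big).
\end{equation}
Near a state with $y=0$, its period map has the form \eqref{eq:germ}.

Consider the states in which $\hat Q$ is horizontal, $G$ is vertical, and the binary moves counterclockwise on a horizontal circle. They form a cylinder in $\cZ$, parametrized by $(y,\hat Q)\in\R\times S^1$. Let $\cZ_\pm$ be the component of $\cZ\cap\{\pm y>0\}$ which meets this cylinder. In the CR3BP it is all of $\cZ\cap\{\pm y>0\}$. We call $V=y\hat Q$ the asymptotic velocity. If a solution tends to a state in $\cZ_\pm$ as $s\to\pm\infty$, we denote this state by $\pi_\pm$.

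\begin{lemma}\label{lem:escape}
Let $\zeta\in\cZ_\pm$. The map $\pi_\pm$ is defined and analytic for small $x>0$, for $(y,w)$ near $\zeta$, and for all $s$. There $(x,\pi_\pm,s)$ are analytic coordinates, whose range contains $(0,\varepsilon)\times O\times S^1$ for some $\varepsilon>0$ and some ball $O$ around $\zeta$.
\end{lemma}

\begin{proof}
We treat $\pi_+$. Take complex initial data with $(y,w)$ near $\zeta$ and $r=\Re(1/x)$ large. As long as $(y,w)$ stays near $\zeta$, equation \eqref{eq:slow} gives $\frac d{ds}\Re(1/x)\ge\fc$. So the total variation of $(y,w)$ is at most $C\int_0^\infty(r+\fc s)^{-2}ds\le C/r$. Hence $(y,w)$ does stay near $\zeta$ and converges uniformly. The limit $\pi_+=(y,w)+O(1/r)$ is holomorphic in $(x,y,w)$, and it is analytic in $s$ because it is invariant under the flow. By Cauchy's estimates, for small real $x$ the map $(y,w)\mapsto\pi_+$ is $C^1$-close to the identity.
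\end{proof}


\section{Near parabolic infinity: proof of Theorem \ref{thm:local}}

\subsection{Interpolating vector fields}

We approximate $f$ by two flows. The first is integrable and accurate to a fixed order. The second is exponentially accurate, but only close to $\{x=0\}$. The following lemma is proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:normal}
Let $N\ge4$. There are real-analytic coordinates $(y,I)$, $I=(h,w)$, centered at the origin, in which $x=y^2-h$ and the set $\{x=0,\,y>0\}$ is unchanged. In them there is a real-analytic vector field
\[
X=-a(y,I)\,x^2\,\partial_y,
\]
with $a_0:=a(0)>0$ independent of $N$, such that on a fixed complex neighborhood of the origin the following hold.
\begin{enumerate}
\item[i)] The flow $\Phi^t$ of $X$ satisfies $f=\Phi^1+O(x^N)$.
\item[ii)] For every small $\delta>0$ there is a holomorphic vector field $Y$ on $\{|x|<3\delta\}$, real at real points, with $|Y-X|\le C|x|^N$. Its flow $\Psi^t$ satisfies
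\[
|f-\Psi^1|\le e^{-\fc/\delta}|x|^N\qquad\text{for }|x|\le\delta .
\]
\end{enumerate}
The constants do not depend on $\delta$.
\end{lemma}

We use these coordinates for the rest of the section. The integer $N$ will be fixed in Lemma \ref{lem:shadow}.

\subsection{Complex orbits}

Choose a small $y_0>0$ and then $0<\delta_1\ll y_0^2$. For complex $I$ with $|I|<\delta_1$ in the maximum norm, put
\[
\gamma_I(t)=\Phi^t(y_0,I),\qquad S=\{h\ne0:\ |\arg h|<5\pi/9\}.
\]
We call $(t,I)$, with $t\ge0$, \emph{admissible} if $h\in S$, or if $|x|\ge2|h|$ along $\gamma_I([0,t])$. We write $R=R(t)=\Re(1/x)$ along $\gamma_I$.

\begin{lemma}\label{lem:model}
If $(t,I)$ is admissible, then $\gamma_I$ is defined on $[0,t]$ and satisfies
\[
|y|\le2y_0,\qquad R\le|x|^{-1}\le2R,\qquad |x|\le6|y|^2,\qquad a_0|y|\le\dot R\le3a_0|y| .
\]
In particular, $R$ is increasing and $R(t)\ge\fc\,t^{2/3}$.
\end{lemma}

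\begin{proof}
We have $\frac d{dt}(1/x)=2ay$. Suppose that $|\arg x|\le\pi/3$ and $|y|\le2y_0$ up to some time. If $h\in S$, the angle between $h$ and $x$ is less than $8\pi/9$. So $y^2=h+x$ lies in $S$, and $|y|^2\ge\cos(4\pi/9)|x|\ge|x|/6$. Both conclusions also hold if $|x|\ge2|h|$. By continuity, $|\arg y|<5\pi/18$.

Since $a$ is close to $a_0$, the number $2ay$ lies in the convex cone $\{|\arg|<\pi/3\}$, and its real part is between $a_0|y|$ and $3a_0|y|$. Hence $1/x$ stays in the interior of this cone and $R$ increases. Moreover, $|y|^2\le\delta_1+1/R(0)<4y_0^2$. So the two assumptions persist. The last claim follows from $\dot R\ge\fc R^{-1/2}$.
\end{proof}

For admissible $(t,I)$ we introduce a norm and complex balls by
\[
\|(\hat y,\hat I)\|_t=|\hat y|+R(t)^{1/2}|\hat I|,\qquad B_n(t,I)=\{p:\ \|p-\gamma_I(t)\|_t\le R(t)^{-n}\}.
\]

\begin{lemma}\label{lem:shadow}
There is an integer $L\ge1$, depending only on $a_0$, such that the following holds for $N=L+5$ and $y_0$ small. If $t\geq0$, $j\in\mathbb N$, $(t+j,I)$ is admissible and $n\in\{L+1,L+2\}$, then
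\[
f^{-j}\big(B_n(t+j,I)\big)\subset B_n(t,I).
\]
On this ball, $f^{-j}$ has Lipschitz constant at most $(R(t+j)/R(t))^L$ with respect to $\|\cdot\|_{t+j}$ and $\|\cdot\|_t$.
\end{lemma}

\begin{proof}
It suffices to take $j=1$. Put $R=R(t)$, $R'=R(t+1)$ and $\theta=|y(t)|/R$. By Lemma \ref{lem:model}, $\theta\ge R^{-3/2}/4$. For small $y_0$, the values of $x$ and $y$ on $\gamma_I([t,t+1])$ and on $B_2(t+1,I)$ differ from those at $\gamma_I(t)$ by factors close to $1$. In particular, $1+a_0\theta/2\le R'/R\le2$.

We have $f^{-1}(y,I)=(y+\tilde ax^2,\,I+O(x^N))$ with $\tilde a(0)=a_0$. The derivatives of $\tilde ax^2$ with respect to $y$, $h$ and $w$ are
\[
4\tilde axy+O(x^2),\qquad -2\tilde ax+O(x^2),\qquad O(x^2).
\]
Therefore $\|Df^{-1}v\|_t\le(1+M\theta)\|v\|_{t+1}$ on $B_2(t+1,I)$. Here $M$ depends only on $a_0$, since the terms whose constants depend on $N$ contribute $o(\theta)$ as $y_0\to0$. Choose $L\ge2M/a_0$. Then $1+M\theta\le(R'/R)^L$, and the Lipschitz bound follows by convexity of the balls.

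Finally, $f^{-1}(\gamma_I(t+1))=\gamma_I(t)+O(R^{-N})$. So the image of $B_n(t+1,I)$ lies within distance
\[
(R'/R)^L(R')^{-n}+CR^{1/2-N}\le R^{-n}\big(R/R'+CR^{-5/2}\big)
\]
of $\gamma_I(t)$. The bracket is less than $1$, because $R/R'\le1-\fc R^{-3/2}$ and $R$ is large.
\end{proof}

We now fix $N$ and $y_0$ and write $B=B_{L+1}$. The real points of $\bigcup_{0\le t\le1}B(t,0)$ form a compact subset $\mathcal K$ of the domain of $F$. So $F$ extends to a bounded holomorphic function on a complex neighborhood $\mathcal N$ of $\mathcal K$. The dynamics transports this extension towards infinity.

\begin{lemma}\label{lem:extend}
After decreasing $\delta_1$, there is $j_0$ with the following property. If $j\ge j_0$, $0\le t\le1$ and $(t+j,I)$ is admissible, then $f^{-j}(B(t+j,I))\subset\mathcal N$. Hence $F_j:=F\circ f^{-j}$ is holomorphic and uniformly bounded on these balls, and it equals $F$ at their real points.
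\end{lemma}

\begin{proof}
By Lemma \ref{lem:shadow}, the set in question lies in $f^{-j_0}(B(t+j_0,I))$, whose diameter is at most $C/R(j_0)\le Cj_0^{-2/3}$. Fix $j_0$ large. The latter set contains $f^{-j_0}(\gamma_I(t+j_0))$. As $I\to0$, this point tends to $f^{-j_0}(\gamma_0(t+j_0))\in\mathcal K$, uniformly in $t$. This gives the inclusion. The backward iterates of a real point are real and stay in $\{x>0\}$, so $F_j=F$ there.
\end{proof}

Let $h\in S$. The compact sets $f^{-j}(B_{L+2}(t+j,I))$ are nested, and their diameters tend to zero. Hence
\[
W(t,I):=\lim_{j\to\infty}f^{-j}(\gamma_I(t+j))\in B_{L+2}(t,I)
\]
exists, with locally uniform convergence. It is continuous in $t$, holomorphic in $I$, and satisfies $W(t+1,I)=f(W(t,I))$. For real $I$ it is a real curve in $\{x>0\}$ which tends to the fixed point $(\sqrt h,I)$. By Lemma \ref{lem:extend}, the Fourier coefficients
\[
A_k(I)=\int_0^1F(W(t,I))\,e^{-2\pi ikt}\,dt
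\]
are bounded and holomorphic on $\{|I|<\delta_1,\ h\in S\}$.

\subsection{The passage through the apocenter}

We use twice the following form of the two-constants theorem. If a holomorphic function on a fixed plane domain is bounded by $C$, and is $O(e^{-\fc/\rho})$ on a fixed boundary arc, then it is $O(e^{-\fc'/\rho})$ on each compact subset, for some $\fc'>0$.

\begin{proposition}\label{prop:small}
Fix $k\ge1$ and a real $w$ with $|w|<\delta_1$. Then $A_k(\rho,w)=O(e^{-\fc/\rho})$ as $\rho\to0^+$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We define a substitute for $A_k$ on a full disk of energies.

While $|x|\ge2|h|$, we have $|y|^2\le\frac32|x|$ and hence $\frac d{dt}|x|^{-3/2}\le6a_0$. Fix a small $\tau>0$ and put $j=\lfloor\tau\rho^{-3/2}\rfloor$. For small $\rho$ and $|h|\le3\rho$, the pair $(j+1,I)$ is then admissible, and $7\rho\le|x|\le C\rho$ on $\gamma_I([j,j+1])$. Let $Y$ and $\Psi^t$ be given by Lemma \ref{lem:normal} with $\delta=C_0\rho$, where $C_0$ is a large constant.

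Put $I_\rho=(\rho,w)$. For $u\in\C$ with $|u|<3$, define
\[
p(u)=\gamma_{(\rho u,w)}(j)+W(j,I_\rho)-\gamma_{I_\rho}(j).
\]
Then $p(1)=W(j,I_\rho)$, and $p(u)$ is real for real $u$. For $0\le t\le1$ we have
\[
\Psi^t(p(u))=\gamma_{(\rho u,w)}(j+t)+O(\rho^{L+2}).
\]
The corresponding ball $B$ contains a Euclidean ball of radius $\fc\rho^{L+3/2}$ with the same center. So, within distance $\rho^{L+2}$ of $\Psi^t(p(u))$, the function $F_j$ is defined and
\begin{equation}\label{eq:lip}
|F_j|\le C,\qquad |dF_j|\le\rho^{-L-2}.
\end{equation}
In particular,
\[
b(u)=\int_0^1F_j\big(\Psi^t(p(u))\big)e^{-2\pi ikt}\,dt
\]
is holomorphic on $\{|u|<3\}$ and bounded uniformly in $\rho$.

\medskip\noindent
\textbf{Step 2.} We show that $A_k(I_\rho)=b(1)+O(e^{-\fc/\rho})$.

Fix $t\in[0,1]$. For $l\ge0$ put
\[
p_l=W(j+l+t,I_\rho),\qquad p_l'=\Psi^t\big(W(j+l,I_\rho)\big),\qquad R_l=R(j+l+t).
\]
Both points lie in $B(j+l+t,I_\rho)$. Since $\Psi^t$ commutes with $\Psi^1$, Lemma \ref{lem:normal} gives $f^{-1}(p'_{l+1})=p'_l+O(e^{-\fc/\rho}R_l^{-N})$. By Lemma \ref{lem:shadow}, the numbers $\epsilon_l=R_l^L\|p_l-p_l'\|_{j+l+t}$ satisfy
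\[
\epsilon_l\le\epsilon_{l+1}+Ce^{-\fc/\rho}R_l^{-4},\qquad \epsilon_l\le2/R_l\to0 .
\]
Summing over $l$ and using $R_l\ge\fc(j+l)^{2/3}$, we get $|p_0-p_0'|=O(e^{-\fc/\rho})$. Since $F(p_0)=F(W(t,I_\rho))$, the claim follows from \eqref{eq:lip}.

\medskip\noindent
\textbf{Step 3.} We follow $p(u)$ to the incoming side for $u$ near $-1$.

Replacing $(f,y)$ by $(f^{-1},-y)$ preserves the form of $X$. So Lemmas \ref{lem:model}--\ref{lem:extend} also apply to $\gamma^-_I(t)=\Phi^{-t}(-y_0,I)$ and $F_j^-=F\circ f^j$. We assume that the constants were chosen for both sides.

Use the coordinates $(\eta,u,w)=(y/\sqrt\rho,\,h/\rho,\,w)$ and the time $\rho^{3/2}t$. As $\rho\to0$, both $X$ and $Y$ converge to
\[
X_0=-a(0,0,w)(\eta^2-u)^2\partial_\eta,
\]
uniformly on compact subsets of $\{|\eta^2-u|<C_0\}$. The $\eta$-coordinate $\eta_\rho$ of $\gamma_{(\rho u,w')}(j)$ is a uniformly bounded holomorphic function of $(u,w')$. For real arguments it satisfies
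\[
\rho^{3/2}j=\int_{\eta_\rho}^{y_0/\sqrt\rho}\frac{d\eta}{a(\sqrt\rho\,\eta,\rho u,w')(\eta^2-u)^2}.
\]
By dominated convergence, $\eta_\rho\to\eta_*$, where $\int_{\eta_*}^\infty(\eta^2-u)^{-2}d\eta=a(0,0,w')\tau$. By Vitali's theorem, the convergence is locally uniform for complex arguments. Likewise, the $\eta$-coordinate of $\gamma^-_{(\rho u,w')}(j)$ tends to $-\eta_*$.

For $u<0$, the trajectory of $X_0$ from $(\eta_*,u,w)$ meets the hypersurface $\{\eta=-\eta_*\}$ transversely, at time
\[
T_0(u)=\frac{\pi}{2a(0,0,w)}(-u)^{-3/2}-2\tau .
\]
The implicit function theorem gives a disk $D$ centered at $-1$, independent of $\rho$, and holomorphic functions $T(u)$ and $I'(u)=(\rho u'(u),w'(u))$ on $D$, such that
\[
\Psi^{T(u)}(p(u))=\gamma^-_{I'(u)}(j)=:p^-(u).
\]
They are real for real $u$, and $(\rho^{3/2}T,u',w')\to(T_0,u,w)$ uniformly. Since $T_0'(-1)>0$, after shrinking $D$ we have $\Re T'\ge\fc\rho^{-3/2}$ on $D$. Therefore
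\begin{equation}\label{eq:twist}
\Im T(u)\le-\fc\rho^{-3/2}|\Im u|\qquad\text{on }D^-:=D\cap\{\Im u<0\}.
\end{equation}
As in Step 1, the bounds \eqref{eq:lip} hold for $F_j^-$ near $\Psi^t(p^-(u))$, $-1\le t\le0$. So
\[
b^-(u)=\int_{-1}^0F_j^-\big(\Psi^t(p^-(u))\big)e^{-2\pi ikt}\,dt
\]
is holomorphic and uniformly bounded on $D$.

\medskip\noindent
\textbf{Step 4.} We compare the two sides.

Let $u\in D$ be real, let $t\in[T-1,T]$, and put $l=\lfloor t\rfloor\le C\rho^{-3/2}$. In the rescaled coordinates, $\Psi^1$ has Lipschitz constant $1+O(\rho^{3/2})$ near the trajectory of $p(u)$, and it differs from $f$ by $O(e^{-\fc/\rho})$. Hence the first $l$ iterates under $f$ of $\Psi^{t-l}(p(u))$ stay in $\{x>0\}$, and
\[
f^l\big(\Psi^{t-l}(p(u))\big)=\Psi^t(p(u))+O(e^{-\fc/\rho}).
\]
The invariance of $F$ and the bound on $dF_j^-$ give
\[
F\big(\Psi^{t-l}(p(u))\big)=F\big(\Psi^t(p(u))\big)+O(e^{-\fc/\rho}).
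\]
Multiplying by $e^{-2\pi ikt}$ and integrating over $[T-1,T]$, we obtain
\begin{equation}\label{eq:match}
b(u)-e^{-2\pi ikT(u)}b^-(u)=O(e^{-\fc/\rho}),\qquad u\in D\cap\R .
\end{equation}

By \eqref{eq:twist}, the left-hand side is uniformly bounded on $D^-$. So \eqref{eq:match} also holds, with a smaller $\fc$, on a fixed closed disk $D'\subset D^-$. On $D'$ the second term is $O(e^{-\fc\rho^{-3/2}})$, again by \eqref{eq:twist}. Thus $b=O(e^{-\fc/\rho})$ on $D'$. The two-constants theorem on $\{|u|<3\}\setminus D'$ now gives $b(1)=O(e^{-\fc/\rho})$. Together with Step 2, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix $k\geq1$ and a real $w$. The function $\phi(\xi)=A_k(\xi^{-9/10},w)$ is bounded and holomorphic on a half-plane $\{\Re\xi\ge\xi_0\}$. By Proposition \ref{prop:small}, it is $O(e^{-\fc\xi^{10/9}})$ for real $\xi$. For every $n$, the Phragm\'en--Lindel\"of principle shows that $e^{n(\xi-\xi_0)}\phi(\xi)$ is bounded in the upper and lower quadrants. So it is bounded on the half-plane by its supremum on the boundary line, which does not depend on $n$. Letting $n\to\infty$ gives $\phi=0$.

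Thus, for real $I$ with $h>0$, all non-constant Fourier modes of the real periodic function $t\mapsto F(W(t,I))$ vanish. So this function is constant.
\end{proof}


\section{First integrals and scattering}

Let $F$ be a first integral as in Theorem \ref{thm:restricted} or Theorem \ref{thm:full}.

\begin{proposition}\label{prop:factor}
There are real-analytic functions $F_\pm\colon\cZ_\pm\to\R$ such that $F=F_\pm\circ\pi_\pm$ wherever $\pi_\pm$ is defined.
\end{proposition}

\begin{proof}
Call $\zeta\in\cZ_+$ good if $F$ takes a single value on $\pi_+^{-1}(\zeta)$. In a chart $(0,\varepsilon)\times O\times S^1$ from Lemma \ref{lem:escape}, this means that $F(x,\zeta,s)$ is independent of $(x,s)$. By analyticity and invariance under the flow, it suffices that $F(x,\zeta,0)$ is constant for small $x$. So Theorem \ref{thm:local}, applied to the period map of \eqref{eq:slow} at a point of the cylinder with $y=0$, gives a non-empty open set of good states.

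If the good states have an interior point in $O$, then all of $O$ is good, by analyticity. Since $\cZ_+$ is connected, every state is good. The charts show that the resulting function $F_+$ is analytic. Reversing time gives $F_-$.
\end{proof}

We now turn the relation $F_+\circ\pi_+=F_-\circ\pi_-$ into a linear condition. Suppose that for each large $\ell$ we are given charts on $\cZ_+$ and on $\cZ_-$, whose ranges contain a fixed neighborhood of a point $\zeta_*\in\R^{d+1}$. Let $\mathcal B\subset\C^{d+1}$ be a small ball around $\zeta_*$, and let $\Omega_\ell\subset\C$ be a connected open set containing $0$. Let
\[
P_\ell^\pm\colon\Omega_\ell\times\mathcal B\to\C^{d+1}
\]
be holomorphic maps with the following properties.
\begin{enumerate}
\item[(S1)] For real $(\sigma,\zeta)$, the points $P_\ell^\pm(\sigma,\zeta)$ are the coordinates of the states $\pi_\pm$ of one solution.
\item[(S2)] $P_\ell^\pm(\sigma,\zeta)-\zeta\to0$ uniformly on $\Omega_\ell\times\mathcal B$ as $\ell\to\infty$.
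\item[(S3)] There are a disk $D\subset\C$, affine maps $\sigma_\ell\colon D\to\Omega_\ell$ and numbers $\varepsilon_\ell>0$ such that $\varepsilon_\ell^{-1}(P_\ell^\pm(\sigma_\ell(z),\zeta)-\zeta)$ converges locally uniformly to a map $K^\pm(z,\zeta)$.
\end{enumerate}
Put $K(z)=K^+(z,\zeta_*)-K^-(z,\zeta_*)$.

\begin{lemma}\label{lem:criterion}
If $F_+$ is not constant, there is a real covector $\lambda\neq0$ such that $\lambda(K(z))$ is independent of $z$. In the given charts, $\lambda$ is a limit of normalized differentials of $F_+$.
\end{lemma}

\begin{proof}
Since $dF_+\ne0$ on a dense set, we can choose real points $\zeta_\ell\to\zeta_*$ with $dF_+(\zeta_\ell)\ne0$. Along a subsequence, the normalized differentials $\lambda_\ell$ converge to some $\lambda\neq0$. By (S2), the equation $P_\ell^+(\sigma,\zeta)=\zeta_\ell$ has a holomorphic solution $\zeta(\sigma)$ on $\Omega_\ell$. It is real for real $\sigma$ and tends uniformly to $\zeta_*$.

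For real $\sigma$, differentiate $F_+\circ P_\ell^+=F_-\circ P_\ell^-$ along the kernel of $dP_\ell^-$. This gives
\[
\lambda_\ell\Big(\partial_\sigma P_\ell^+-\partial_\zeta P_\ell^+\,(\partial_\zeta P_\ell^-)^{-1}\,\partial_\sigma P_\ell^-\Big)=0\qquad\text{at }(\sigma,\zeta(\sigma)).
\]
Since $\lambda_\ell$ does not depend on $\sigma$, the left-hand side is holomorphic on $\Omega_\ell$, and so it vanishes there. Put $\sigma=\sigma_\ell(z)$, multiply by $\sigma_\ell'/\varepsilon_\ell$, and let $\ell\to\infty$. By Cauchy's estimates we obtain $\lambda(K'(z))=0$.
\end{proof}

Note that $F_\pm$ are evaluated only at real states. Only the scattering maps are continued to complex phases.


\section{Proof of Theorem \ref{thm:restricted}}

\subsection{Fast flybys}

Replace $Q$ by $\ell Q$, and let the primaries have phase $s=t+\sigma$. The equation of motion and the level become
\begin{equation}\label{eq:fast}
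\ddot Q=\ell^{-3}\nabla_QU\big(Q,q(t+\sigma)/\ell\big),\qquad H_0-\ell^{-3}U=c\,\ell^{-2},
\end{equation}
where $H_0=\frac12|\dot Q|^2-G_3$. The limiting motions are the straight lines
\[
Q(t)=v\big(b\,\mathbf n_1+(t-t_0)\mathbf n_2\big).
\]
We describe the orthonormal pair $(\mathbf n_1,\mathbf n_2)$ by the longitude $\varphi$ of the node, the inclination $\vartheta$, and the angle $g$ from the node to $\mathbf n_1$. In the plane, $\vartheta=g=0$. With $\omega_1=\cos^2(\vartheta/2)$, $\omega_2=\sin^2(\vartheta/2)$ and $t'=t-t_0$, we have
\begin{equation}\label{eq:line}
Q_+=ve^{i\varphi}\big(\omega_1e^{ig}(b+it')+\omega_2e^{-ig}(b-it')\big),\qquad H_0=v^2\big(\tfrac12-b\cos\vartheta\big).
\end{equation}

The quantities $v,b,\varphi,\vartheta,g$ are functions of $(\dot Q,G)$, so they are also defined for asymptotic states. We work near the line with $v=1$, $\varphi=g=t_0=0$ and $b\cos\vartheta=\frac12$. In space, $b$ is a large number to be fixed in Lemma \ref{lem:lines}. Put $\zeta=(v,\varphi)$ in the plane and $\zeta=(v,b,\varphi,g)$ in space. Then $(H_0,\zeta)$ are local coordinates for the pairs $(\dot Q,G)$, and $\zeta$ is a chart on $\cZ_\pm$.

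Let $\Omega_\ell=\{|\Im\sigma|<\log(\varepsilon\ell)\}$, where $\varepsilon>0$ is small and fixed. Then $q(t+\sigma)/\ell=O(\varepsilon)$ for real $t$. Given $(\sigma,\zeta)\in\Omega_\ell\times\mathcal B$, start at $t=0$ on the line with $t_0=0$ and coordinates $(H_0,\zeta)$. Here $H_0=O(\ell^{-2})$ is determined from \eqref{eq:fast} by the implicit function theorem.

As long as $\dot Q$ stays near its initial value, the squared distances to the primaries have real part at least $\fc(1+t^2)$. So $\nabla_QU$ and $Q\times\nabla_QU$ are $O((1+t^2)^{-1})$. Hence the solution exists for all real $t$, and $(\dot Q,G)$ has total variation $O(\ell^{-3})$. The limits $P_\ell^\pm$ of $\zeta$ as $t\to\pm\infty$ therefore satisfy (S1) and (S2).

Now put $\sigma_\ell(z)=z+i\log\ell$, with $z$ in a disk in $\{\Im z<\log\varepsilon\}$. Then $q_-/\ell=e^{-i(t+z)}$ and $q_+/\ell\to0$. So $U$ converges to
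\[
U_\infty=\sum_jm_j\big(|Q|^2-\kappa_jQ_+e^{-i(t+z)}\big)^{-1/2}=\sum_{k\ge0}\binom{2k}{k}\frac{M_k}{4^k}\,\frac{Q_+^k}{|Q|^{2k+1}}\,e^{-ik(t+z)} .
\]
By dominated convergence, (S3) holds with $\varepsilon_\ell=\ell^{-3}$. For every covector $\lambda$,
\begin{equation}\label{eq:born}
\lambda(K(z))=\int_\R\delta Q\cdot\nabla_QU_\infty\,dt,\qquad \delta Q=\partial_{\dot Q}(\lambda\cdot\zeta),
\end{equation}
where the integral is taken along the base line. The function $\lambda\cdot\zeta$ is a first integral of free motion. Its Hamiltonian vector field $\delta$ is therefore a variation of the base line through straight lines, with $\delta v=0$.

\subsection{The scattering integrals}

For $k\ge1$ and a line with $v=1$, put
\[
\cA_k=\int_\R\frac{Q_+^k}{|Q|^{2k+1}}\,e^{-ikt}\,dt .
\]

\begin{lemma}\label{lem:lines}
In the spatial case, let $b$ be sufficiently large. Suppose that a real variation $\delta$ of the base line preserves $v$, $b\cos\vartheta$, $\cA_2$ and $\cA_4$ to first order. Then $\delta b=\delta\vartheta=\delta g=0$ and $\delta\varphi=\delta t_0$.
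\end{lemma}

\begin{proof}
By \eqref{eq:line},
\[
\cA_k=e^{ik(\varphi+g-t_0)}\sum_{l=0}^k\binom kl\omega_1^{k-l}\omega_2^le^{-2ilg}\,\Theta_{k,l}(b),
\]
where $\Theta_{k,l}=\int_\R(b+it)^{-l-1/2}(b-it)^{l-k-1/2}e^{-ikt}dt$. We use the formula
\begin{equation}\label{eq:gamma}
Z^{-p}=\frac1{\Gamma(p)}\int_0^\infty\xi^{p-1}e^{-Z\xi}\,d\xi,\qquad \Re Z>0,\quad p>0,
\end{equation}
for both factors. Fourier inversion gives
\[
\Theta_{k,l}(b)=\frac{2\pi e^{-kb}}{\Gamma(l+\frac12)\Gamma(k-l+\frac12)}\int_0^\infty\xi^{l-1/2}(k+\xi)^{k-l-1/2}e^{-2b\xi}\,d\xi>0 .
\]
In the plane, $\delta b=0$ and $\cA_2=e^{2i(\varphi-t_0)}\Theta_{2,0}(\frac12)$, and the claim follows.

In space, $\vartheta$ is determined by $b\cos\vartheta=\frac12$, so $\omega_{1,2}=\frac12\pm\frac1{4b}$. The last formula gives $\Theta_{k,l}'\le-k\Theta_{k,l}$. As $b\to\infty$, it also gives
\[
k\,\frac{\Theta_{k,1}}{\Theta_{k,0}}=\frac{2k-1}{4b}+O(b^{-2}),\qquad \frac{\Theta_{k,l}}{\Theta_{k,0}}=O(b^{-2})\quad(l\ge2).
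\]
The functions $\log|\cA_2|$ and $\arg(\cA_4/\cA_2^2)$ depend only on $(b,g)$. The first is even in $g$ and the second is odd. So their Jacobian at $g=0$ is diagonal, with entries
\[
\partial_b\log|\cA_2|\le-2+O(b^{-2}),\qquad \partial_g\arg(\cA_4/\cA_2^2)=-\frac1{2b}+O(b^{-2}).
\]
For large $b$ we conclude that $\delta b=\delta g=\delta\vartheta=0$. Then $\delta\arg\cA_2=0$ gives $\delta\varphi=\delta t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:restricted}]
Suppose that $F_+$ is not constant, and take $\lambda$ from Lemma \ref{lem:criterion}. Since $F_+$ is invariant under rotations about the vertical axis, $\lambda$ has no $d\varphi$-component. So the variation $\delta$ in \eqref{eq:born} preserves $G_3=v^2b\cos\vartheta$ as well as $v$. The expression \eqref{eq:born} is a power series in $e^{-iz}$, and it is constant. As $M_2,M_4>0$, it follows that $\delta\cA_2=\delta\cA_4=0$.

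By Lemma \ref{lem:lines}, $\delta$ is a multiple of the Hamiltonian vector field of $H_0$. Thus $\lambda\cdot d\zeta$ is a multiple of $dH_0$. This is impossible, because $\lambda\ne0$ and $(H_0,\zeta)$ are coordinates. Hence $F_+$ is constant. Then $F$ is constant on an open set, and therefore on the connected manifold $\Sigma_c$.
\end{proof}


\section{Proof of Theorem \ref{thm:full}}

\subsection{Flybys of a tight binary}

When the third body escapes fast, the binary is small. Multiply lengths by $\ell^2$ and times by $\ell^3$, so that the level becomes $(E/\ell^2,\ell J)$. Write the horizontal part of the asymptotic velocity as $V_\pm=\pm ive^{\pm i\alpha}$. By \eqref{eq:laws}, the elements $\be$ determine $|V|$ and the nearly vertical vector
\begin{equation}\label{eq:G}
G=(\ell J-\Lambda(\be))/\nu_2 .
\end{equation}
Since $V\perp G$, the pair $\zeta=(\be,\alpha)$ is a chart for large $\ell$, and
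\begin{equation}\label{eq:speed}
v=v_0(\be)+O(\ell^{-2}),\qquad v_0=\sqrt{\nu_1/(\nu_2\sa)}.
\end{equation}
As base point $\zeta_*$ we take $\alpha=0$ and the circular binary
\[
q(s)=(\cos s,\ \cos\vartheta\sin s,\ \sin\vartheta\sin s).
\]
In the plane $\vartheta=0$. In space, $\vartheta>0$ is a small number to be fixed in Lemma \ref{lem:rank}. Decreasing $\vartheta$ to $0$ shows that these states belong to $\cZ_\pm$.

For a small fixed $\varepsilon>0$, consider the convex domain
\[
\Omega_\ell=\big\{\sigma:\ |\arg(1\pm i\sigma)|<\varepsilon,\ \ \Re(1\pm i\sigma)>1/(\varepsilon\ell)\ \text{ for both signs}\big\}.
\]
Given $(\sigma,\zeta)\in\Omega_\ell\times\mathcal B$, we start at $s=0$ with elements $\be$ and
\[
Q_\pm=\frac{G_3}{v}e^{\pm i\alpha}(1\pm i\sigma),\qquad \dot Q_\pm=\pm ive^{\pm i\alpha},\qquad Q\cdot G=\dot Q\cdot G=0,
\]
where $G$ is given by \eqref{eq:G}. Then $Q\times\dot Q=G$, so the total angular momentum is $\ell J$. The initial value of $v$ is determined by the energy.

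\begin{lemma}\label{lem:flyby}
For large $\ell$ these solutions exist for all real $s$. The limits $P_\ell^\pm$ of $(\be,\alpha)$ as $s\to\pm\infty$ satisfy \textup{(S1)} and \textup{(S2)}.
\end{lemma}

\begin{proof}
Put $d_\pm(s)=\ell|1\pm i\sigma|+|s|$. Then $d_\pm\ge1/\varepsilon$, $d_+d_-\ge\ell$ and $d_\pm\le3\ell\,d_\mp$.

Suppose that $\be$, $\dot Q_\pm$ and $\dot s$ stay in a small fixed neighborhood of their base values. Then $dQ_\pm/ds$ is close to $\pm iv_0$, while $Q_\pm(0)$ is close in argument to the positive axis. So $Q_\pm$ avoids the negative axis, and $\fc d_\pm\le|Q_\pm|\le Cd_\pm$. Conservation of angular momentum and $Q\cdot G=0$ give $|Q_3|\le C(d_++d_-)/\ell$. Hence $|Q_3|^2\le Cd_+d_-/\ell$, and the squared distances in $U$ are
\[
(Q_+-\kappa_jq_+)(Q_--\kappa_jq_-)+(Q_3-\kappa_jq_3)^2=Q_+Q_-\big(1+O(\varepsilon+\ell^{-1})\big).
\]
So $U$ continues holomorphically, and
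\begin{equation}\label{eq:force}
|U|\le\frac{C}{\sqrt{d_+d_-}},\qquad |\nabla_QU|+|\nabla_qU|\le\frac{C}{\sqrt{d_+d_-}}\Big(\frac1{d_+}+\frac1{d_-}\Big).
\end{equation}

At $s=0$ we have $U=O(\ell^{-1/2})$ and $\dot Q_3=O(\ell^{-1})$. So the energy equation has a unique solution $v$ near $v_0$. It is holomorphic and equals $v_0(\be)+O(\ell^{-1/2})$. The integral over $s\in\R$ of the last bound in \eqref{eq:force} is $O(\ell^{-1/2})$. Hence $(\be,\dot Q)$ has total variation $O(\ell^{-1/2})$, and $\dot s=\sa^{-3/2}+O(\ell^{-1/2})$. So our assumption persists for all $s$. The limits are holomorphic because the convergence is locally uniform.
\end{proof}

Define $\sigma_\ell(z)$ by $1-i\sigma=z/\ell$, with $z$ in a small disk around a large positive number. Put $\beta=|J|/(\nu_2v_0)$ and $t=\sa^{3/2}s$. On bounded intervals of $s$,
\[
Q_+/\ell\to2\beta e^{i\alpha},\qquad Q_-\to e^{-i\alpha}(\beta z-iv_0t),\qquad Q_3=O(1).
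\]
Thus the gradient of $\ell^{1/2}U$ with respect to $(Q,q)$ converges to $(2\beta e^{i\alpha})^{-1/2}$ times the gradient of
\[
\mathcal V=\sum_jm_j(Q_--\kappa_jq_-)^{-1/2}.
\]
By \eqref{eq:force}, it is dominated by $C(1+|s|)^{-3/2}$. So (S3) holds with $\varepsilon_\ell=\ell^{-1/2}$. Write $K=(K_\be,K_\alpha)$.

We have $\ddot Q_-=2(1+m_3)\partial U/\partial Q_+$, and $\mathcal V$ does not depend on $Q_+$. Hence the values of $V_-=-ive^{-i\alpha}$ at the two ends differ by $o(\ell^{-1/2})$. By \eqref{eq:speed},
\begin{equation}\label{eq:alpha}
K_\alpha=-i\,(d\log v_0)(K_\be).
\end{equation}
Next, let $\chi$ be a complex covector in the variables $\be$. Then
\begin{equation}\label{eq:kick}
\chi(K_\be(z))=\frac{m_3}{\nu_1\sqrt{2\beta}}\int_\R\delta q_-\,\frac{\partial\mathcal V}{\partial q_-}\,dt,\qquad \delta q=\partial_{\dot q}(\chi\cdot\be),
\end{equation}
where $q$ is the base circle and $Q_-=\beta z-iv_0t$.

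\subsection{The response of the binary}

\begin{lemma}\label{lem:rank}
Suppose that $\chi(K_\be(z))$ is independent of $z$. In the plane, $\chi=0$. In space, if $\vartheta>0$ is sufficiently small, $\chi$ is a multiple of $d\Lambda_1-i\,d\Lambda_2$.
\end{lemma}

\begin{proof}
Put $u=e^{-it}$. With $\omega_1=\cos^2(\vartheta/2)$ and $\omega_2=\sin^2(\vartheta/2)$, we have $q_-=\omega_1u+\omega_2u^{-1}$. The field $\delta q$ is the position component of the Hamiltonian vector field of the Kepler integral $\chi\cdot\be$. So $\chi\mapsto\delta q$ is an isomorphism onto the complexified space of energy-preserving variations of the circular solution.

This space is spanned by the infinitesimal rotations and by two variations of the eccentricity vector. In the complex coordinate of its own plane, a Kepler ellipse with $\sa=1$ and small eccentricity vector $\epsilon\in\C$ is $e^{it}-\frac32\epsilon+\frac12\bar\epsilon e^{2it}+O(|\epsilon|^2)$. So the last two variations give, up to constant factors,
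\begin{equation}\label{eq:ecc}
\delta q_-=\omega_1u^2-3\omega_2\qquad\text{and}\qquad \delta q_-=\omega_2u^{-2}-3\omega_1 .
\end{equation}
A rotation $\delta q=\mathbf r\times q$ gives $\delta q_-=-i\mathbf r_3q_-+i\mathbf r_-q_3$. In the plane, this is a multiple of $u$. In space, these functions span $\langle u,u^{-1}\rangle$. The rotations with $\delta q_-=0$ are the multiples of $\mathbf r=(1,-i,0)$, and they correspond to $d\Lambda_1-i\,d\Lambda_2$. The functions \eqref{eq:ecc} together with $u^{\pm1}$ are linearly independent. So in both cases it suffices to prove that $\delta q_-=0$.

Expand
\[
\frac{\partial\mathcal V}{\partial q_-}=\sum_{n\ge0}\frac{\Gamma(n+\frac32)}{\sqrt\pi\,n!}\,M_{n+1}\,q_-^n\,Q_-^{-n-3/2}.
\]
By \eqref{eq:gamma} and Fourier inversion, $\int_\R u^kQ_-^{-n-3/2}dt$ vanishes for $k\le0$. For $k\geq1$ it equals
\[
\frac{2\pi}{v_0\Gamma(n+\frac32)}\Big(\frac k{v_0}\Big)^{n+1/2}e^{-k\beta z/v_0}.
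\]
Let $[\,\cdot\,]_k$ denote the coefficient of $u^k$. Then \eqref{eq:kick} is a nonzero multiple of
\[
\sum_{k\ge1}\sqrt k\,c_k\,e^{-k\beta z/v_0},\qquad c_k=\sum_{n\ge0}\frac{M_{n+1}}{n!}\Big(\frac k{v_0}\Big)^n\big[\delta q_-\,q_-^n\big]_k .
\]
The double series converges absolutely for $\Re(\beta z)>1$, since $|\kappa_j|<1$ and $|q_-|\le1$. So the hypothesis means that $c_k=0$ for all $k\geq1$.

First let $\vartheta=0$, so that $q_-=u$. For $\delta q_-=u,\,1,\,u^2,\,u^{-1}$, the sequences $k!\,(v_0/k)^kc_k$ are, up to nonzero constants,
\[
M_k,\qquad M_{k+1},\qquad \frac{k-1}kM_{k-1},\qquad \frac k{k+1}M_{k+2}.
\]
We claim that they are linearly independent. A linear relation has the form
\[
\sum_{j=1}^2m_j\kappa_j^k\Big(C_1+C_2\kappa_j+C_3\frac{k-1}{k}\kappa_j^{-1}+C_4\frac k{k+1}\kappa_j^2\Big)=0,\qquad k\ge1 .
\]
The numbers $\kappa_1,\kappa_2$ are distinct and nonzero, so the sequences $\kappa_1^k,\kappa_2^k$ are independent over the rational functions of $k$. Hence each bracket vanishes as a rational function. Its poles give $C_3=C_4=0$, and then $\kappa_1\ne\kappa_2$ gives $C_1=C_2=0$. This proves the claim and settles the planar case.

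In space, consider the sequences $(c_k)$ belonging to $u$, $u^{-1}$ and the two functions \eqref{eq:ecc}. Their terms depend continuously on $\vartheta$, and by the claim some $4\times4$ minor is nonzero at $\vartheta=0$. It remains nonzero for small $\vartheta>0$. Hence $\delta q_-=0$.
\end{proof}

To reach every component of the level, we need the following fact. It is part of the classical description of the integral manifolds, compare \cite{Sm}, and we prove it in Appendix \ref{app:B}.

\begin{lemma}\label{lem:components}
Let $E<0$ and $J\ne0$. For each component of $\Sigma_{E,J}$, the bodies can be numbered so that it contains all horizontal states in $\Sigma_{E,J}$ with $|q|/|Q|$ sufficiently small.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:full}]
Fix a component and number the bodies as in Lemma \ref{lem:components}. Suppose that $F_+$ is not constant, and take $\lambda=\lambda_\be+\lambda_\alpha\,d\alpha$ from Lemma \ref{lem:criterion}. By \eqref{eq:alpha}, Lemma \ref{lem:rank} applies to $\chi=\lambda_\be-i\lambda_\alpha\,d\log v_0$. Thus
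\[
\lambda_\be-i\lambda_\alpha\,d\log v_0=\varkappa\,(d\Lambda_1-i\,d\Lambda_2)
\]
for some $\varkappa\in\C$, where $\varkappa=0$ in the plane. We have $dv_0\neq0$, and in space $dv_0$, $d\Lambda_1$, $d\Lambda_2$ are independent at the base point. Since $\lambda$ is real, the imaginary part of this equation gives $\lambda_\alpha=\varkappa=0$. Then $\lambda=0$, a contradiction.

So $F_+$ is constant. By Lemma \ref{lem:escape}, $F$ is constant on an open set which contains horizontal states with $|q|/|Q|$ arbitrarily small. Hence it is constant on the chosen component.
\end{proof}


\appendix

\section{Proof of Lemma \ref{lem:normal}}\label{app:A}

We first work in the coordinates of \eqref{eq:germ}. Following \cite{GV}, put $\Delta\phi=\phi\circ f-\phi$ and
\[
X_n=\sum_{k=1}^n\frac{(-1)^{k-1}}k\Delta^k\mathrm{id}.
\]
The operator $\Delta$ raises the order of vanishing along $\{x=0\}$ by at least one, and $\Delta^k\mathrm{id}$ is divisible by $x^{k+1}$. On formal power series in $x$, the logarithm of the automorphism $1+\Delta$ is therefore a well-defined derivation. It is a formal vector field with time-one map $f$, and it agrees with $X_n$ modulo $x^{n+2}$. So the time-one map of $X_n$ agrees with $f$ modulo $x^{n+2}$. Taking $X=X_N$ proves i).

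Fix a small $\varepsilon>0$ and let $\mathcal P_\theta=\{|x|\le\theta\delta,\ |y|,|w|\le\theta\varepsilon\}$ for $1\le\theta\le4$. In the coordinates $(x/\delta,y/\varepsilon,w/\varepsilon)$, the map $f$ moves points of $\mathcal P_4$ by at most $C\delta$. Let $n=\lfloor\fc_0/\delta\rfloor$ with $\fc_0$ small. Cauchy's estimate gives
\[
\sup_{\mathcal P_{\theta-1/n}}|\Delta\phi|\le Cn\delta\sup_{\mathcal P_\theta}|\phi|\le\tfrac12\sup_{\mathcal P_\theta}|\phi| .
\]
Since $|\Delta^N\mathrm{id}|\le C\delta^{N+1}$ on $\mathcal P_4$, we get $|\Delta^k\mathrm{id}|\le C2^{N-k}\delta^{N+1}$ on $\mathcal P_3$ for $N\le k\le n$. Put $Y=X_n$. Then $Y-X$ is $O(\delta^{N+1})$ on $\mathcal P_3$ and divisible by $x^{N+1}$. By the Schwarz lemma, $|Y-X|\le C|x|^{N+1}$. In particular, $\Psi^1$ maps $\mathcal P_2$ into $\mathcal P_3$. The difference $f-\Psi^1$ is bounded on $\mathcal P_2$ and divisible by $x^{n+2}$. So on $\mathcal P_1$,
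\[
|f-\Psi^1|\le C\Big(\frac{|x|}{2\delta}\Big)^{n+2}\le C2^{-n}\delta^{-N}|x|^N\le e^{-\fc/\delta}|x|^N .
\]
This proves ii). Both statements survive an analytic change of coordinates.

It remains to choose the coordinates. The field $X/x^2=\Xi+O(x)$ does not vanish at the origin, so we may write it as $-\partial_\eta$ in coordinates $(\eta,\tilde I)$. By \eqref{eq:germ}, we have $\partial_\eta x=0$ and $\partial_\eta^2x=a_1a_2>0$ at the origin. The analytic Morse lemma with parameters gives $x=\tilde y^2-h(\tilde I)$ with $\partial_\eta\tilde y>0$. Since $dx\ne0$, we have $dh\ne0$. So $h$ can be completed to coordinates $I=(h,w)$ on the space of $\tilde I$. Then $X=-ax^2\partial_{\tilde y}$, where $a=\partial_\eta\tilde y$ and $2a(0)^2=a_1(0)a_2(0)$. On $\{x=0\}$ we have $2a\tilde y=\partial_\eta x=a_1y$, so $\tilde y$ and $y$ have the same sign there. Renaming $\tilde y$ as $y$ finishes the proof. \qed

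\section{Proof of Lemma \ref{lem:components}}\label{app:B}

Let $\mathcal U$ be the total force function and $\mathcal I$ the moment of inertia. For a configuration $r$, let $T_J(r)\in(0,\infty]$ be the least kinetic energy of a velocity with angular momentum $J$. If it is finite, it is attained exactly by an infinitesimal rigid rotation. Put $\mathfrak K=\{T_J<E+\mathcal U\}$.

Over a point of $\mathfrak K$, the states in $\Sigma_{E,J}$ form a sphere of dimension at least two, and the projection to $\mathfrak K$ is proper. So connected subsets of $\mathfrak K$ have connected preimages. A solution which never enters $\mathfrak K$ is rigid, and hence a relative equilibrium \cite[Chapter V]{Wi}. Thus every component of $\Sigma_{E,J}$ contains a state over $\mathfrak K$.

A collinear configuration in $\mathfrak K$ is perpendicular to $J$, so it is horizontal. For a triangle with inertia tensor $\mathbb I$ we have $T_J=\frac12J\cdot\mathbb I^{-1}J$, and the normal is the axis of largest moment. Turning the normal to the vertical along the shortest arc therefore does not increase $T_J$. So each component of $\mathfrak K$ contains a horizontal configuration.

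Write a horizontal configuration as $\varrho\hat r$ with $\mathcal I(\hat r)=1$. It lies in $\mathfrak K$ if and only if
\[
\frac{|J|^2}{2\varrho^2}-\frac{\mathcal U(\hat r)}{\varrho}<E .
\]
The admissible $\varrho$ form an interval. It is non-empty exactly when $\mathcal U(\hat r)^2>2|E||J|^2$, and then it contains $|J|^2/\mathcal U(\hat r)$. On the shape sphere, $\mathcal U$ has no local maximum, since its critical points are the Lagrange minima and the Euler saddles. So each component of $\{\mathcal U^2>2|E||J|^2\}$ contains a punctured disk around a binary collision. The horizontal configurations in $\mathfrak K$ with shape in such a disk form a connected set. The horizontal states over this set are dense among the horizontal states of $\Sigma_{E,J}$ with these shapes. This proves the lemma. \qed


\end{document}
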